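\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,total={6.6in,9.8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\B}{\mathrm{B}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cj}[1]{{}^{#1}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uy}{\underline{y}}
\newcommand{\uz}{\underline{z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\title{Undecidability of Hurwitz Equivalence\\ for Lefschetz Fibrations}
\author{Claude}
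\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $g\geq 2$, we prove that no algorithm decides whether two factorizations of the identity into positive Dehn twists on a surface of genus $g$ are Hurwitz equivalent. This answers a question of Auroux, and the bound on $g$ is sharp. More precisely, we construct two non-isomorphic Lefschetz fibrations of genus $g$ on which all computable invariants agree. When $g$ is even, their total spaces are simply connected and homeomorphic. We obtain similar results for Lefschetz pencils, for braid monodromies of cuspidal curves, and for quasipositive factorizations of braids.

\medskip\noindent
\textbf{MSC 2020:} 57K43 $\cdot$ 57K20 $\cdot$ 20F36 $\cdot$ 20F10
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and previous work}

Let $\Mod_g$ be the mapping class group of the closed oriented surface $\Sigma_g$ of genus $g$. A Lefschetz fibration of genus $g$ over the sphere is encoded by a \emph{positive factorization} of the identity: a tuple of right-handed Dehn twists about essential curves whose product is $1$. For $g\geq2$, two fibrations are isomorphic exactly when their factorizations are related by Hurwitz moves and a global conjugation \cite{Kas80,Mat96}. Lefschetz pencils are encoded in the same way by factorizations of a boundary multitwist. By Donaldson's theorem \cite{Don99}, these describe all closed integral symplectic $4$-manifolds.

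Comparing factorizations is therefore the basic step in the combinatorial approach to symplectic $4$-manifolds. It is known as the \emph{Hurwitz problem}, and Auroux asked whether it is decidable \cite[\S2]{Aur06}. The same question arises for braid monodromy factorizations of cuspidal plane curves \cite{KT00}.

Several results point to a positive answer. In genus $1$, the length is a complete invariant \cite{Moi77}. In genus $2$, Siebert and Tian classified the fibrations with irreducible fibres and transitive monodromy \cite{ST05}. In higher genus, Auroux classified fibrations with a section up to stabilization by fibre sums \cite{Aur05}.

The closest negative result is that of Liberman and Teicher \cite{LT05}: Hurwitz equivalence is undecidable in $F_2\times F_2$, and hence in the braid groups $\B_n$ for $n\geq5$. Their factors are arbitrary group elements, so this does not apply to Dehn twists or to powers of half twists. Every finitely presented group is also known to be the fundamental group of a Lefschetz fibration \cite{ABKP,Kor09}. This does not settle the question either, as it gives no way of turning a proof that a group is trivial into Hurwitz moves. To our knowledge, the Hurwitz problem was open in every genus $g\geq2$.

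\subsection{Approach of this work}

We start from Seguin's count of the components of Hurwitz spaces \cite{Seg24}. There, braid orbits of tuples in a finite group are sorted by the subgroup they generate. They are then controlled by a factorization lemma whose mechanism is the following: \emph{a block of product one can be conjugated by any element of the group generated by the remaining entries} \cite[\S2.5 and \S3.3]{Seg24}. This principle goes back to Conway and Parker, and appears in \cite{Cau12} and, for Dehn twists, in \cite{Aur05}. For finite groups, it shows that orbits are few. We apply it to infinite groups, at two levels:
\begin{itemize}
\item For tuples of Dehn twists, it turns membership in the monodromy group into Hurwitz equivalence.
\item For tuples in an auxiliary simple group $\Lambda$, it provides braids which conjugate a block of product one, either from inside the block or from outside. The stabilizer of the tuple thus contains a fibre product over $\Lambda$, of the kind Mihailova used to obtain unsolvable membership problems \cite{Mih58}.
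\end{itemize}
The difficulty is to connect the two levels, because a monodromy group must be generated by Dehn twists satisfying a positive relation. The connection is a lantern relation (Lemma~\ref{lem:braids}~(iii)). It expresses the diagonal elements of the fibre product through twisted fibre sums of the Matsumoto--Cadavid--Korkmaz fibration \cite{Mat96,Cad98,Kor01}. Such sums were used in \cite{Kor09} to prescribe fundamental groups. We also borrow from Miller \cite{Mil81} the use of recursively inseparable sets.

\subsection{Presentation of the results}

\subsubsection{Terminology.}

We write $\sim$ for Hurwitz equivalence (see \S\ref{ssn:tuples}). Two tuples are \emph{isomorphic} if one is Hurwitz equivalent to a global conjugate of the other. In each situation below, the entries are taken from finitely many conjugacy classes of a finitely generated group. An entry is given to an algorithm as a fixed representative of its class together with a word for a conjugating element.

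\begin{definition}\label{def:insep}
Two tuples $F,F'$ with the same length and product are \emph{inseparable} if there is no algorithm which halts on all tuples with this length and product, answers ``yes'' on those Hurwitz equivalent to $F$, and answers ``no'' on those Hurwitz equivalent to $F'$.
\end{definition}

\subsubsection{Main theorem.}

Let $\Mod_g^2$ be the mapping class group in genus $g$ with two boundary components.

\begin{theorem}\label{thm:main}
Each of the following families contains two tuples which are inseparable and not isomorphic.
\begin{enumerate}
\item For every $g\geq2$: positive factorizations of $1$ in $\Mod_g$. When $g$ is even, the two total spaces can be taken simply connected and homeomorphic. (See Propositions~\ref{prop:allgenera} and~\ref{prop:simplyconn}.)
\item For every $g\geq5$: positive factorizations of $1$ in $\Mod_g$ into nonseparating twists. (See Proposition~\ref{prop:nonsep}.)
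\item For infinitely many $g$: positive factorizations of the boundary multitwist of $\Mod_g^2$ into nonseparating twists, that is, Lefschetz pencils with irreducible fibres. (See Proposition~\ref{prop:cable}.)
\item For infinitely many $d$: factorizations of the full twist of $\B_d$ into half twists and cubes of half twists. (See Proposition~\ref{prop:cable}.)
\item Tuples of positive half twists in $\B_{12}$. (See Proposition~\ref{prop:half}.)
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $g\geq2$, and let $F,F'$ be as in Theorem~\ref{thm:main}~(i).
\begin{enumerate}
\item No algorithm decides whether a positive factorization is Hurwitz equivalent to $F$, nor whether it is isomorphic to $F$.
\item Every computable invariant of Hurwitz equivalence takes the same value on $F$ and $F'$. In particular, their images in any finite quotient $G$ of $\Mod_g$ define the same component of the Hurwitz space of marked $G$-covers.
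\end{enumerate}
\end{corollary}

Indeed, the failure of either statement gives an algorithm forbidden by Definition~\ref{def:insep}. Together with \cite{Moi77}, this shows that the Hurwitz problem for Lefschetz fibrations of genus $g$ over the sphere is decidable if and only if $g\leq1$.

\subsubsection{What is not proved.}

Our examples in genus $2$, $3$ and $4$ have reducible fibres. We do not treat irreducible fibres in these genera, nor pencils of small genus. We give no bound on the length of $F$. Finally, we do not know whether the two simply connected total spaces in Theorem~\ref{thm:main}~(i) are diffeomorphic.

\subsection{Outline}

\begin{itemize}
\item Section~\ref{sn:objects} collects the facts we need about tuples, braids and groups.
\item Section~\ref{sn:insep} constructs two tuples of braids $F,F'$ and shows that they are inseparable (Theorem~\ref{thm:insep}).
\item Section~\ref{sn:distinct} shows that they are not isomorphic, and deduces each part of Theorem~\ref{thm:main} by a choice of parameters.
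\end{itemize}

\section{Presentation of the objects}\label{sn:objects}

\subsection{Tuples}\label{ssn:tuples}

We write $\cj{h}y=hyh^{-1}$ and $[y,z]=yzy^{-1}z^{-1}$. For a tuple $\uy$ of elements of a group, $\pi\uy$ is its product, $\gen{\uy}$ is the group it generates, and $\cj{h}\uy$ is its entrywise conjugate. Juxtaposition of tuples means concatenation. The group $\B_n$ acts on the left on $n$-tuples by
\[
\sigma_i\cdot(\dots,y_i,y_{i+1},\dots)=(\dots,\cj{y_i}y_{i+1},y_i,\dots),
\]
and \emph{Hurwitz equivalence} is the orbit relation. The action preserves $\pi\uy$ and $\gen{\uy}$, and commutes with conjugation. For all tuples $X,Y$ we have $XY\sim(\cj{\pi X}Y)X$ and $\cj{\pi X}X\sim X$. By Artin's theorem, a braid is determined by its action on a basis of a free group.

Here is the form of the conjugation principle that we use.

\begin{lemma}\label{lem:conj}
Let $C$ be a tuple of product $z$, and let $E=E_1\cdots E_r$ be a concatenation of tuples such that $\cj{z}E_i\sim E_i$ for all $i$. Then $EC\sim E\,\cj{h}C$ for every $h\in\gen{\pi E_1,\dots,\pi E_r}$. In particular, if $z$ is central, this holds for any tuple $E$ and every $h\in\gen{E}$.
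\end{lemma}

\begin{proof}
Any tuple $C$ of product $z$ satisfies $CE_i\sim(\cj{z}E_i)C\sim E_iC$, so it can be moved freely between the blocks $E_i$. The element $\tau=\pi E_i$ commutes with $z$, so $\cj{\tau}C$ also has product $z$. Hence $E_iC\sim(\cj{\tau}C)E_i\sim E_i\,\cj{\tau}C$, and $EC\sim E\,\cj{\tau}C$. As this holds for all $C$ of product $z$, it extends to inverses and products of the elements $\pi E_i$.
\end{proof}

\subsection{Braids}

Let $T_{[i,j]}$ be the full twist on the strands $i,\dots,j$. It conjugates the entries $i,\dots,j$ of a tuple by their product. For $i\leq l<j$, the braid
\begin{equation}\label{eq:w}
w=w'w'',\qquad w'=\sigma_{l-1}\cdots\sigma_i,\qquad w''=\sigma_{l+1}^{-1}\cdots\sigma_{j-1}^{-1},
\end{equation}
carries the entries $i$ and $j$, unchanged, to the positions $l$ and $l+1$. The half twist $\beta_{i,j}=w^{-1}\sigma_lw$ acts on the entries $i,\dots,j$ by
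\begin{equation}\label{eq:band}
(y,z_1,\dots,z_p,y')\longmapsto\big(\cj{y}y',\ \cj{yy'^{-1}}z_1,\dots,\cj{yy'^{-1}}z_p,\ y\big).
\end{equation}
Thus $\beta_{i,j}$ does not depend on $l$, and it fixes a tuple if and only if the entries $i$ and $j$ are equal.

Cut the first $rk$ strands into $r\geq2$ \emph{blocks} of size $k\geq2$, and identify $\B_k$ with the braids on the first block. Let $T_i$ be the full twist on block $i$. Put
\[
\beta_i=\beta_{i,k+i},\qquad H=(\beta_1,\dots,\beta_k),\qquad \rho=\pi H .
\]
Let $H_i$ and $\rho_i$ be the copies of $H$ and $\rho$ on the blocks $i$ and $i+1$. The entries of $H$ all fix a tuple if and only if its first two blocks are equal.

\begin{lemma}\label{lem:braids}
\leavevmode
\begin{enumerate}
\item If $\uy,\uz$ are $k$-tuples with products $p,q$, then $\rho\cdot(\uy\,\uz)=(\cj{pq^{-1}}\uz)\,\uy$.
\item The braid $T_1\cdots T_r$ commutes with every $\rho_i$, and
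\[
T_{[1,rk]}=(\rho_{r-1}\cdots\rho_1)^r\,T_1^r\cdots T_r^r .
\]
\item For $1\leq i\leq k$ we have $(\beta_iT_1)^2=u_iv_i$, where $u_i\in\B_k$ and $v_i$ centralizes $\B_k$. If $\uy$ is a $k$-tuple whose product is central in $\gen{\uy}$, then $u_i\cdot\uy=\cj{y_i^{-1}}\uy$.
\end{enumerate}
\end{lemma}

For $r=2$, part (ii) is the braid form of the Matsumoto--Cadavid--Korkmaz relation. The $\rho_i$ are the swap maps of \cite{BMV17}.

\begin{proof}
(i) Let $\delta=\sigma_1^{-1}\cdots\sigma_{k-1}^{-1}\in\B_k$, so that $\delta^k=T_1^{-1}$. By \eqref{eq:band}, $\beta_i$ acts on the entries $i,\dots,k+i$ by $(y)\,\uz\mapsto\cj{y}(\delta\cdot\uz)\,(y)$. Applying $\beta_k,\dots,\beta_1$ in turn gives $\cj{p}(\delta^k\cdot\uz)\,\uy$, as claimed.

(ii) By (i), both $\rho T_1T_2$ and $T_1T_2\rho$ map $\uy\,\uz$ to $\cj{p}(\uz\,\uy)$, which proves the commutation. In the same way, $\rho_{r-1}\cdots\rho_1T_1\cdots T_r$ maps $\uy_1\cdots\uy_r$ to $\cj{\pi\uy_1}(\uy_2\cdots\uy_r\,\uy_1)$. Its $r$-th power conjugates the whole tuple by its product, so it equals $T_{[1,rk]}$.

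(iii) Put $J_l=\sigma_{l-1}\cdots\sigma_1\sigma_1\cdots\sigma_{l-1}=T_{[1,l]}T_{[1,l-1]}^{-1}$. Then $J_{k+1}=\sigma_kJ_k\sigma_k$. Since $T_{[1,k-1]}$ commutes with $\sigma_k$ and $T_1$, this gives
\[
(\sigma_kT_1)^2=T_{[1,k-1]}\,T_{[1,k+1]}.
\]
Write $\beta_i=w^{-1}\sigma_kw$ as in \eqref{eq:w}, with $l=k$. Here $w'\in\B_k$ and $w''$ centralizes $\B_k$, so $w$ commutes with $T_1$. Conjugating the displayed relation gives the factorization, with
\[
u_i=w'^{-1}T_{[1,k-1]}w',\qquad v_i=w''^{-1}T_{[1,k+1]}w''.
\]
The last entry of $w'\cdot\uy$ is $y_i$, and its other entries have product $(\pi\uy)y_i^{-1}$. So $T_{[1,k-1]}$ conjugates all of $w'\cdot\uy$ by $y_i^{-1}$.
\end{proof}

Let $U=\gen{u_1,\dots,u_{k-1}}\subseteq\B_k$. Let $\uy$ be a $k$-tuple whose product is central in $\gen{\uy}$. By (iii), there is a surjective homomorphism
\begin{equation}\label{eq:kappa}
\kappa_{\uy}:U\longrightarrow\gen{\uy}/Z(\gen{\uy}),\qquad u_i\longmapsto y_i,
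\end{equation}
characterized by $u\cdot\uy=\cj{\kappa_{\uy}(u)^{-1}}\uy$. Its kernel is the stabilizer of $\uy$ in $U$.

\subsection{Letters and their lifts}\label{ssn:lifts}

Let $n=2g+2\geq6$. We view $\B_n$ as the mapping class group of a disc with $n$ punctures, and $n$-tuples as homomorphisms defined on the fundamental group of the punctured disc.

\begin{definition}
A \emph{letter} is either a half twist, or a conjugate of $T_{[1,k]}^{\varepsilon}$ with $3\leq k\leq n-3$. Here $\varepsilon=2$ if $k$ is odd (an \emph{odd letter}) and $\varepsilon=1$ if $k$ is even (an \emph{even letter}). An $n$-tuple is \emph{adapted} to a half twist if it is fixed by it. It is adapted to an odd or even letter if it kills the curve about which that letter twists. It is adapted to a tuple of letters if it is adapted to each entry.
\end{definition}

For example, a tuple is adapted to $T_i^\varepsilon$ exactly when its $i$-th block has product $1$. A tuple $\psi$ adapted to $t$ is fixed by $t$, and $w\cdot\psi$ is adapted to $\cj{w}t$ for every $w\in\B_n$.

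We recall some standard facts \cite[Chapters~4 and~9]{FM12}. The branched double cover of the disc gives homomorphisms $\B_n\to\Mod_g^2\to\Mod_g$. The image in $\Mod_g$ is the centralizer $\cH_g$ of the hyperelliptic involution $\iota$. The quotient $\cH_g/\gen{\iota}$ is the mapping class group $M_n$ of the sphere with $n$ punctures. Under these maps:
\begin{itemize}
\item a half twist becomes a nonseparating Dehn twist;
\item an odd letter becomes a separating Dehn twist;
\item an even letter becomes the product of the twists about two disjoint nonseparating curves, which $\iota$ exchanges;
\item $T_{[1,n]}$ becomes the boundary multitwist of $\Mod_g^2$.
\end{itemize}
So a tuple $F$ of letters has a \emph{lift} $\widetilde F$, a tuple of positive Dehn twists in which each even letter contributes two commuting entries. A Hurwitz move on $F$ induces a sequence of Hurwitz moves on $\widetilde F$.

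\begin{lemma}\label{lem:sphere}
Let $F,F'$ be nonempty tuples of half twists and odd letters, whose lifts are isomorphic factorizations of $1$ in $\Mod_g$. If a tuple of product $1$ generating a group $G$ is adapted to $F$, then some such tuple is adapted to $F'$.
\end{lemma}

\begin{proof}
Suppose $\widetilde F'\sim\cj{f}\widetilde F$. Both $\iota$ and $\cj{f}\iota$ centralize $\gen{\widetilde F'}$. Hence $\iota\cdot\cj{f}\iota$ fixes every curve of $\widetilde F'$, and it acts trivially on homology. The curves of a nonempty positive factorization of $1$ fill $\Sigma_g$ \cite{Smi01}, so this element has finite order. The Torelli group is torsion-free, so it is trivial. Thus $f\in\cH_g$, and the images of $F$ and $F'$ in $M_n$ are isomorphic.

A tuple of product $1$ is a homomorphism defined on the fundamental group of the punctured sphere. Whether it is adapted to a letter depends only on the isotopy class, in the sphere, of the arc or curve of that letter. As $n\geq6$, this class is determined by the image of the letter in $M_n$. Now Hurwitz moves and conjugations in $M_n$ lift to $\B_n$. There they preserve the existence of an adapted tuple of product $1$ generating $G$, by the two properties noted above.
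\end{proof}

For even letters and for fundamental groups we use another invariant. Let $\Pi(F)$ be the quotient of $\pi_1(\Sigma_g)$ by the normal closure of the curves of $\widetilde F$. It is an isomorphism invariant of $\widetilde F$. When $\widetilde F$ defines a fibration with a section, $\Pi(F)$ is the fundamental group of the total space \cite[\S8.1]{GS99}.

The group $\pi_1(\Sigma_g)$ has index $2$ in the orbifold group
\[
O=\gen{\mu_1,\dots,\mu_n\mid\mu_i^2,\ \mu_1\cdots\mu_n}.
\]
The set of curves of $\widetilde F$ is $\iota$-invariant, so $\Pi(F)$ has index $2$ in the quotient $O(F)$ of $O$ by the same curves. A half twist imposes the equality of the meridians at the two ends of its arc. A letter twisting about a curve $c$ imposes $c^\varepsilon=1$. Two consequences will be used:
\begin{enumerate}[label=(O\arabic*)]
\item The tuple $\underline\mu$ of generators of $O(F)$ is fixed by $\gen{F}$.
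\item If $F$ has no odd letter, then $\underline\mu$ is adapted to $F$. Moreover, every adapted tuple of product $1$ whose entries square to $1$ is a homomorphic image of $\underline\mu$.
\end{enumerate}

\subsection{Two groups}

Fix disjoint recursively enumerable sets $P,Q\subseteq\mathbb{N}$ such that no recursive set contains $P$ and misses $Q$. For instance, take the codes of the Turing machines which halt with output $0$ and with output $1$, respectively.

\begin{lemma}[cf.\ \cite{Mil81}]\label{lem:gamma}
There are a finitely presented group $\Gamma$, a word $s$ of infinite order in $\Gamma$, and a computable sequence of words $e_j$, such that $e_j=1$ in $\Gamma$ for $j\in P$ and $e_j=s$ in $\Gamma$ for $j\in Q$.
\end{lemma}

\begin{proof}
The recursively presented group $\gen{s,e_0,e_1,\dots\mid e_j=1\ (j\in P),\ e_j=s\ (j\in Q)}$ is free on $s$ and the remaining $e_j$. The Higman--Neumann--Neumann construction embeds it in a recursively presented group on two generators, and sends $e_j$ to a word computable from $j$. By Higman's theorem, that group embeds in a finitely presented one. See \cite[Theorems~IV.3.1 and~IV.7.1]{LS77}.
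\end{proof}

\begin{theorem}[Schupp \cite{Sch76}]\label{thm:schupp}
For all integers $p\geq2$ and $q\geq3$, every countable group embeds in a simple group generated by an element of order $p$ and an element of order $q$.
\end{theorem}

\subsection{Chart of notations}

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Notation} & \textbf{Reference} & \textbf{Short description}\\
\hline
$T_i,\ \beta_i,\ H,\ \rho$ & before Lemma~\ref{lem:braids} & twists on blocks, half twists between blocks\\
$U,\ \kappa_{\uy}$ & Equation~\eqref{eq:kappa} & braids conjugating the first block\\
$\widetilde F,\ \Pi(F),\ O(F)$ & \S\ref{ssn:lifts} & lift of a tuple of letters, and its groups\\
$\Gamma,\ s,\ e_j$ & Lemma~\ref{lem:gamma} & group encoding $P$ and $Q$\\
$\Lambda,\ \ux,\ \phi,\ \cS,\ \cG$ & top of Section~\ref{sn:insep} & setting for Sections~\ref{sn:insep} and~\ref{sn:distinct}\\
$A,\ E,\ F,\ F',\ \gamma$ & \S\ref{ssn:seeds}, \S\ref{ssn:pair} & the seed and the tuples built from it\\
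\hline
\end{tabular}
\end{center}

\section{Construction of two factorizations. Part 1: inseparability}\label{sn:insep}

Throughout this section and the next, we fix the following data:
\begin{itemize}
\item an integer $k\geq3$, and $n=2g+2\in\{2k,2k+2\}$;
\item a simple group $\Lambda$ containing $\Gamma$;
\item a $k$-tuple $\ux$ of product $1$ generating $\Lambda$, with $x_k^2=1$ if $n=2k+2$.
\end{itemize}
The first $2k$ strands form two blocks of size $k$. We define an $n$-tuple $\phi$ of product $1$ and a quotient $\cG$ of $\B_n$ by
\[
\phi=\ux\,\ux,\quad\cG=\B_n\quad\text{if }n=2k;\qquad\qquad
\phi=\ux\,\ux\,(x_k,x_k),\quad\cG=\cH_g\quad\text{if }n=2k+2.
\]
Let $\cS\subseteq\B_n$ be the stabilizer of $\phi$, and let $\kappa=\kappa_{\ux}:U\twoheadrightarrow\Lambda$. The group $\cS$ contains $T_1$, $T_2$, every $\beta_i$, and $\ker\kappa$.

We proceed in three steps. In \S\ref{ssn:blocks} we list the tuples $\ux$ that will be needed. In \S\ref{ssn:seeds} we find a positive relation inside $\cS$. In \S\ref{ssn:pair} we encode $P$ and $Q$ in products of conjugates of that relation.

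\subsection{Choices of the block}\label{ssn:blocks}

\begin{lemma}\label{lem:blocks}
In each of the following cases, there exist $\Lambda\supseteq\Gamma$ simple and a generating $k$-tuple $\ux$ of product $1$ with the stated property.
\begin{enumerate}[label=(\alph*)]
\item $k\geq3$ is odd, $x_1^2\neq1$, and $(x_2,\dots,x_k,x_1)$ is a conjugate of $\ux$.
\item $k\geq3$ and $x_k^2=1$.
\item $k\geq6$ and $x_i^2=1$ for all $i$.
\item $k=6$ and $\ux=(x,y,x,y,x,y)$ with $xyx=yxy$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), Theorem~\ref{thm:schupp} gives $\Lambda=\gen{a,b}$ with $a,b$ of order $k$. If $ba^{-1}$ and $b^2a^{-1}$ both squared to $1$, then $ba^{-1}$ would invert $b$, and $\Lambda$ would be finite. After replacing $b$ by $b^2$ if needed, we may therefore assume $(ba^{-1})^2\neq1$. Put $x_i=\cj{a^{i-1}}(ba^{-1})$. The product is $b^ka^{-k}=1$, and $\cj{a}\ux=(x_2,\dots,x_k,x_1)$. The nontrivial subgroup $\gen{\ux}$ is normalized by $a$ and by $b=x_1a$, so it is $\Lambda$.

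In the other cases, take $\Lambda=\gen{a,b}$ with $a$ of order $2$ and $b$ of order $3$. For (b), take $\ux=(1,\dots,1,b,b^{-1}a,a)$. For (c), take $\ux=(a_0,a_0,a_1,a_1,a_2,a_2,1,\dots,1)$ with $a_j=\cj{b^j}a$; these entries generate a normal subgroup. For (d), take $x=b^{-1}a$ and $y=ab^{-1}$, so that $xy=b$ and $xyx=yxy=a$.
\end{proof}

\subsection{Seeds}\label{ssn:seeds}

\begin{definition}
A \emph{seed} is a tuple $A$ of elements of $\cS$ such that:
\begin{itemize}
\item $\gen{A}$ contains $T_1^2$ and $\beta_1,\dots,\beta_{k-1}$, and also $\beta_k$ if $n=2k$;
\item $\pi A=T_{[1,n]}$ if $n=2k$, and $\pi A$ maps to $1$ in $\cH_g$ if $n=2k+2$.
\end{itemize}
\end{definition}

In both cases, the product of a seed is central in $\cG$. Let $\Theta$ be the tuple of letters $(T_1^2,T_2^2)$ if $k$ is odd, and $(T_1,T_1,T_2,T_2)$ if $k$ is even.

\begin{proposition}\label{prop:seed}
There is a seed $A$, called \emph{standard}, which consists of half twists and conjugates of $T_1^\varepsilon$, to which $\phi$ is adapted, and whose entries include $T_1^\varepsilon$, $T_2^\varepsilon$ and $\beta_1,\dots,\beta_{k-1}$.
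\end{proposition}

\begin{proof}
If $n=2k$, take $A=\Theta HH$. Its product is $T_{[1,n]}$ by Lemma~\ref{lem:braids}~(ii).

Suppose $n=2k+2$. We use the breeding technique of \cite{Bay22}, that is, we cancel boundary twists against vanishing cycles. Put
\[
H'=(\beta_1,\dots,\beta_{k-1}),\qquad W=\Theta\,H'\,(\cj{\beta_k}H'),\qquad\sigma=\sigma_{2k+1}.
\]
Then $\pi W=T_1^2T_2^2\rho^2\beta_k^{-2}=T_{[1,2k]}\beta_k^{-2}$. On the sphere, $T_{[1,2k]}$ and $\sigma^2$ are the twist about the same curve. So $\pi W=\sigma^2\beta_k^{-2}$ in $M_n$.

By \eqref{eq:w}, $\beta_k=w^{-1}\sigma_{2k-1}w$ with $w=\sigma_{2k-2}\cdots\sigma_k$, and $w$ commutes with $\sigma$. The last four entries of $w\cdot\phi$ all equal $x_k$. Hence the Garside half twist $\Delta$ on the last four strands fixes $w\cdot\phi$. Conjugation by $\Delta$ exchanges $\sigma_{2k-1}$ and $\sigma$. Therefore $h=w^{-1}\Delta w$ lies in $\cS$, and conjugation by $h$ exchanges $\beta_k$ and $\sigma$.

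It follows that $W\,\cj{h}W$ has product $1$ in $M_n$, hence product $1$ or $\iota$ in $\cH_g$. Take $A=W\,\cj{h}W\,W\,\cj{h}W$. The tuple $\phi$ is adapted to $\Theta$ and $H'$. It is thus adapted to $A$, because $\beta_k$ and $h$ lie in $\cS$.
\end{proof}

For cuspidal curves we need one more seed. Take $k=6$, $n=12$, and $\ux$ as in Lemma~\ref{lem:blocks}~(d). Lemma~\ref{lem:braids}~(ii), applied to three blocks of size $2$, factors $T_{[1,6]}$ as
\[
(\beta_{3,5}\,\beta_{4,6}\,\beta_{1,3}\,\beta_{2,4})^3\,(\sigma_1^3)^2(\sigma_3^3)^2(\sigma_5^3)^2 .
\]
This factorization has the twelve tangencies and six cusps of Zariski's sextic. All $18$ factors fix $\ux$, since $\sigma_1^3$ fixes $(x,y)$ when $xyx=yxy$. Substituting them for each entry of $\Theta$ in $\Theta HH$ gives the \emph{cuspidal seed}. It consists of half twists and cubes of half twists.

\subsection{The inseparable pair}\label{ssn:pair}

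Fix a seed $A$. For a finite subset $Z\subseteq\cS$, let $E$ be the concatenation, in any order, of the tuples $\cj{m}A$ for $m\in Z$. Let $\cM=\gen{E}\subseteq\cS$.

\begin{proposition}\label{prop:encode}
There are a finite set $Z_0\subseteq\cS$ containing $1$ and $T_1$, an element $\gamma\in U\setminus\ker\kappa$, and a computable sequence $\gamma_j\in U$ with the following property. Whenever $Z\supseteq Z_0$, we have
\[
\gamma_j\in[\cM,\cM]\quad\text{for }j\in P,\qquad\qquad\gamma_j\in[\cM,\cM]\,\gamma\quad\text{for }j\in Q.
\]
\end{proposition}

\begin{proof}
Let $R$ be the finite set of defining relators of $\Gamma$. Lift each generator of $\Gamma\subseteq\Lambda$ along $\kappa$. This defines a homomorphism $\lambda$ from the free group on these generators to $U$. We have $\lambda(R)\subseteq\ker\kappa\subseteq\cS$. Set
\[
Z_0=\{1,T_1\}\cup\lambda(R)\cup\lambda(R)\,T_1 .
\]
For $i<k$, the element
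\[
d_i=(\beta_iT_1)^2=\beta_i\cdot\cj{T_1}\beta_i\cdot T_1^2
\]
lies in the group generated by $A$ and $\cj{T_1}A$. So $\cM$ contains $d_i$ and $\cj{\lambda(r)}d_i$ for every $r\in R$. By Lemma~\ref{lem:braids}~(iii), conjugation by $d_i$ agrees on $U$ with conjugation by $u_i$. Consequently,
\begin{equation}\label{eq:inner}
\text{every inner automorphism of $U$ is induced by an element of $\cM$.}
\end{equation}
Let $K_1$ be the normal closure in $U$ of the elements $[\lambda(r),u_i]$, for $r\in R$ and $i<k$. Let $K_2=[K_1,U]$. Since $[\lambda(r),u_i]=[\lambda(r),d_i]\in\cM$, statement \eqref{eq:inner} gives first $K_1\subseteq\cM$, and then $K_2\subseteq[\cM,\cM]$.

The group $\Lambda$ has trivial centre and $s\neq1$. So there are $u,u'\in U$ with $[[s,\kappa(u)],\kappa(u')]\neq1$. Define
\[
\gamma=[[\lambda(s),u],u'],\qquad\gamma_j=[[\lambda(e_j),u],u'].
\]
Then $\kappa(\gamma)\neq1$. The normal closure of $\lambda(R)$ is central in $U/K_1$. Modulo $K_1$, the commutator $[\lambda(e_j),u]$ is therefore equal to $1$ for $j\in P$, and to $[\lambda(s),u]$ for $j\in Q$. Since $K_1$ is central in $U/K_2$, we conclude that $\gamma_j\in K_2$ for $j\in P$ and $\gamma_j\in K_2\gamma$ for $j\in Q$.
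\end{proof}

Call a \emph{witness} for two tuples $F,F'$ a computable sequence of tuples $F_j$, with the same length and product as $F$ and $F'$, such that $F_j\sim F$ for $j\in P$ and $F_j\sim F'$ for $j\in Q$. Two tuples with a witness are inseparable. Indeed, an algorithm as in Definition~\ref{def:insep}, applied to the $F_j$, would define a recursive set containing $P$ and missing $Q$.

\begin{theorem}\label{thm:insep}
Suppose $Z\supseteq Z_0$, and let
\[
F=EA,\qquad F'=E\,\cj{\gamma}A .
\]
The images in $\cG$ of the tuples $F_j=E\,\cj{\gamma_j}A$ form a witness for the images of $F$ and $F'$. If $A$ is standard, the lifts $\widetilde F_j$ form a witness for $\widetilde F$ and $\widetilde F'$ in $\Mod_g$.
\end{theorem}

\begin{proof}
The sequence is computable, because $E$ and $A$ are fixed finite lists of words. All conjugates of $A$ have the same central product in $\cG$. For $j\in P$, apply Lemma~\ref{lem:conj} with $C=A$ and $h=\gamma_j\in\gen{E}$. For $j\in Q$, apply it with $C=\cj{\gamma}A$ and $h=\gamma_j\gamma^{-1}\in\gen{E}$. The last claim holds because Hurwitz moves on letters lift.
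\end{proof}

\section{Construction of two factorizations. Part 2: non-isomorphism}\label{sn:distinct}

We keep the setting of Section~\ref{sn:insep}. The tuple $\phi$ generates $\Lambda$ and is fixed by $\gen{F}$. If $A$ is standard, $\phi$ is also adapted to $F$. In \S\ref{ssn:collapse} we show that, for a suitable $Z$, only tuples generating abelian groups have these properties with respect to $F'$. The remaining subsections deduce the parts of Theorem~\ref{thm:main}.

\subsection{The collapsing lemma}\label{ssn:collapse}

Since $U/\ker\kappa$ is simple, $\ker\kappa$ and $\gamma$ normally generate $U$. Since $U$ is finitely generated, there is a finite set $Y\subseteq\ker\kappa$ such that $Y\cup\{\gamma\}$ normally generates $U$. From now on, $Z$ contains $Z_0\cup Y$. If $n=2k+2$, we also put in $Z$ the braid $\sigma_{2k}$, which lies in $\cS$.

Let $\psi$ be an $n$-tuple in an arbitrary group, and let $C$ be a concatenation of conjugates of $A$. We say that $\psi$ \emph{respects} $C$ in the following cases:
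\begin{itemize}
\item $n=2k$, and $\psi$ is fixed by $\gen{C}$;
\item $n=2k+2$, the seed is standard, and $\psi$ has product $1$ and is adapted to $C$.
\end{itemize}

\begin{lemma}\label{lem:collapse}
Suppose that $\psi$ respects $E$, and let $\uy$ be its first block.
\begin{enumerate}
\item We have $\gen{\psi}=\gen{\uy}$, the product of $\uy$ is central in this group, and every element of $Z\cap\B_k$ fixes $\uy$.
\item If moreover $\psi$ respects $\cj{\gamma}A$, or is fixed by $\gamma$, then $\gen{\psi}$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
First, the two blocks of any tuple respecting $A$ are equal. If $n=2k$, this is because the tuple is fixed by $\beta_1,\dots,\beta_k$. If $n=2k+2$, it is fixed by $\beta_1,\dots,\beta_{k-1}$, and both blocks have product $1$.

In particular, $\psi$ begins with $\uy\,\uy$. Suppose that $m\in\B_k$ and that $\psi$ respects $\cj{m}A$. Then $m^{-1}\cdot\psi$ respects $A$ and begins with $(m^{-1}\cdot\uy)\,\uy$. So $m$ fixes $\uy$. This applies to every $m\in Z\cap\B_k$. For $m=T_1$, it says that $\pi\uy$ is central in $\gen{\uy}$.

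If $n=2k+2$, the tuple $\sigma_{2k}^{-1}\cdot\psi$ respects $A$. Its first block is $\uy$, and its entry in position $2k$ is $\psi_{2k+1}$. So $\psi_{2k+1}=y_k$, and then $\psi_{2k+2}\in\gen{\uy}$ because $\pi\psi=1$. This proves (i).

Under either hypothesis of (ii), $\gamma$ fixes $\uy$. The surjection $\kappa_{\uy}$ of \eqref{eq:kappa} then kills $Y\cup\{\gamma\}$, so it is trivial. Hence $\gen{\uy}$ equals its centre.
\end{proof}

\subsection{Fibrations of every genus}

Let $g\geq2$, and let $k$ be the odd element of $\{g,g+1\}$. If $g$ is even, then $n=2k$ and we take $\ux$ from Lemma~\ref{lem:blocks}~(a). If $g$ is odd, then $n=2k+2$ and we take $\ux$ from Lemma~\ref{lem:blocks}~(b). We use the standard seed.

\begin{proposition}\label{prop:allgenera}
The positive factorizations $\widetilde F$ and $\widetilde F'$ of $1$ in $\Mod_g$ are inseparable and not isomorphic.
\end{proposition}

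\begin{proof}
They are inseparable by Theorem~\ref{thm:insep}. The tuple $\phi$ has product $1$, generates $\Lambda$, and is adapted to $F$. If $\widetilde F$ and $\widetilde F'$ were isomorphic, Lemma~\ref{lem:sphere} would give such a tuple adapted to $F'$. That tuple would respect $F'$, so $\Lambda$ would be abelian by Lemma~\ref{lem:collapse}~(ii). This is false.
\end{proof}

\begin{proposition}\label{prop:simplyconn}
If $g$ is even, $Z$ can be chosen so that the total spaces of $\widetilde F$ and $\widetilde F'$ are simply connected and homeomorphic.
\end{proposition}

\begin{proof}
We enlarge $Z$ in two ways. First, $\kappa(u_1^2)=x_1^2\neq1$. So there is a finite set $Y'\subseteq\ker\kappa$ such that $Y'\cup\{u_1^2\}$ normally generates $U$. Second, the braid $\eta=\sigma_{k-1}\cdots\sigma_1$ maps $\ux$ to $\cj{x_1}(x_2,\dots,x_k,x_1)$, which is a conjugate of $\ux$. As $\kappa$ is surjective, there is $u\in U$ such that $u\eta$ fixes $\ux$. We add $Y'$ and $u\eta$ to $Z$.

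Let $C$ be $F$ or $F'$. By (O1), the generating tuple $\underline\mu$ of $O(C)$ respects $E$. Let $\uy$ be its first block, and apply Lemma~\ref{lem:collapse}~(i). The surjection $\kappa_{\uy}$ kills $Y'$. It also kills $u_1^2$, because $y_1^2=1$. So $O(C)=\gen{\uy}$ is abelian.

Then $u$ acts trivially on $\uy$, and $\eta$ permutes its entries cyclically. Since $u\eta$ fixes $\uy$, all the entries are equal. Thus $|O(C)|\leq2$ and $\Pi(C)=1$. The product of $C$ lifts to a power of the boundary multitwist of $\Mod_g^2$, so the fibration has a section. Its total space is therefore simply connected.

Both total spaces are fibre sums of the same number of copies of the fibration defined by $A$. So they have the same Euler characteristic and, by Novikov additivity, the same signature. Their intersection forms are odd, since a component of a reducible fibre has square $-1$. They are indefinite, since the fibre is a nonzero class of square $0$. The forms are thus isomorphic, and the two smooth manifolds are homeomorphic by Freedman's theorem \cite{Fre82}.
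\end{proof}

\subsection{Irreducible fibres}

Let $g\geq5$, and let $k\geq6$ be the even element of $\{g,g+1\}$. Take $\ux$ from Lemma~\ref{lem:blocks}~(c), with the standard seed. There is no odd letter, so the lifts consist of nonseparating twists.

\begin{proposition}\label{prop:nonsep}
The group $\Pi(F)$ surjects onto $\Lambda$, and $\Pi(F')$ is abelian. Hence the factorizations $\widetilde F$ and $\widetilde F'$, which are inseparable by Theorem~\ref{thm:insep}, are not isomorphic.
\end{proposition}

\begin{proof}
By (O2), $\phi$ defines a surjection $O(F)\to\Lambda$. It remains surjective on $\Pi(F)$, because $\Lambda$ has no subgroup of index $2$. By (O2) again, the generating tuple of $O(F')$ respects $F'$. So $O(F')$ is abelian by Lemma~\ref{lem:collapse}~(ii).
\end{proof}

\subsection{Pencils and plane curves}

Take $k=6$ and $n=12$. We use either Lemma~\ref{lem:blocks}~(c) with the standard seed, or Lemma~\ref{lem:blocks}~(d) with the cuspidal seed. The tuples $F$, $F'$ and $F_j$ have product $T_{[1,12]}^N$, where $N=|Z|+1$. By enlarging $Z$, we can make $N$ as large as we like.

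Now cut $12N$ strands into $N$ blocks of size $12$, and let the $H_i$ refer to these blocks. For a tuple $C$ in $\B_{12}$ of product $T_{[1,12]}^N$, let $C^{(i)}$ be its copy on block $i$, and define
\[
C^\sharp=(H_{N-1}\cdots H_1)^N\,C^{(1)}\cdots C^{(N)},
\]
where the power denotes repeated concatenation. By Lemma~\ref{lem:braids}~(ii), the product of $C^\sharp$ is the full twist of $\B_{12N}$. The tuples fixed by $\gen{C^\sharp}$ are exactly the tuples $\psi\cdots\psi$ in which $\psi$ is fixed by $\gen{C}$.

\begin{proposition}\label{prop:cable}
\leavevmode
\begin{enumerate}
\item For the standard seed, the lifts of $F^\sharp$ and $F'^\sharp$ are factorizations of the boundary multitwist of $\Mod^2_{6N-1}$ into nonseparating twists. They are inseparable and not isomorphic.
\item For the cuspidal seed, $F^\sharp$ and $F'^\sharp$ are factorizations of the full twist of $\B_{12N}$ into half twists and cubes of half twists. They are inseparable and not isomorphic.
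\end{enumerate}
\end{proposition}

\begin{proof}
Here $\cG=\B_{12}$, and $C\sim C'$ implies $C^\sharp\sim C'^\sharp$. So the tuples $F_j^\sharp$ form a witness, and in case (i) so do their lifts. By Lemma~\ref{lem:collapse}~(ii), every tuple fixed by $\gen{F'^\sharp}$ generates an abelian group.

(i) The tuple $F^\sharp$ consists of half twists and even letters, and $\phi\cdots\phi$ is adapted to it. As in Proposition~\ref{prop:nonsep}, $\Pi(F^\sharp)$ surjects onto $\Lambda$. On the other hand, $\Pi(F'^\sharp)$ is abelian by (O1).

(ii) If $F'^\sharp\sim\cj{w}F^\sharp$, then $\gen{F'^\sharp}$ fixes $w\cdot(\phi\cdots\phi)$. This tuple generates the nonabelian group $\Lambda$, a contradiction.
\end{proof}

\subsection{Half twists}

Take $k=3$, $n=6$, the tuple $\ux$ of Lemma~\ref{lem:blocks}~(a), and the standard seed. This provides $\cM=\gen{E}\subseteq\B_6$ and the braids $\gamma,\gamma_j$. We now work in $\B_{12}$, with $H$, $\rho$, $T_1$, $T_2$ referring to two blocks of size $6$.

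Let $V\subseteq\B_6$ consist of $1$, the entries of $E$, and the products of two entries of $E$. Let $L$ be the concatenation of the tuples $\cj{m}H$ for $m\in V$. For $w\in\B_6$, consider the tuple of half twists
\[
D_w=L\ \cj{w}(HH).
\]

\begin{proposition}\label{prop:half}
The tuples $D_1$ and $D_\gamma$ are inseparable and not isomorphic.
\end{proposition}

\begin{proof}
The braid $z=\rho^2=T_{[1,12]}T_1^{-2}T_2^{-2}$ centralizes $\B_6$. So $\cj{w}(HH)$ has product $z$ for every $w\in\B_6$. Moreover, $z$ is the square of the product of $\cj{m}H$, so $\cj{z}(\cj{m}H)\sim\cj{m}H$. By Lemma~\ref{lem:conj}, we get $D_w\sim D_{hw}$ for every $h\in\B_6$ which lies in $\mathcal{N}=\gen{\cj{m}\rho\mid m\in V}$.

We claim that $[\cM,\cM]\subseteq\mathcal N$. By Lemma~\ref{lem:braids}~(i), $\cj{\rho}m$ is the copy $\bar m$ of $m\in\B_6$ on the second block. Hence $\mathcal N$ contains $\nu(m)=\cj{m}\rho\cdot\rho^{-1}=m\bar m^{-1}$ for all $m\in V$. For two entries $m_1,m_2$ of $E$, it therefore contains
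\[
\nu(m_1)\,\nu(m_2)\,\nu(m_2m_1)^{-1}=[m_1,m_2].
\]
Conjugation by $\nu(m)$ agrees on $\B_6$ with conjugation by $m$. So $\mathcal N$ contains the normal closure in $\cM$ of these commutators, which proves the claim. By Proposition~\ref{prop:encode}, the tuples $D_{\gamma_j}$ form a witness for $D_1$ and $D_\gamma$.

Finally, the tuples fixed by $\gen{D_w}$ are the tuples $\psi\psi$ in which $\psi$ is fixed by $\cM$ and by $w$. For $w=1$, they include $\phi\phi$, which generates $\Lambda$. For $w=\gamma$, they all generate abelian groups, by Lemma~\ref{lem:collapse}~(ii). So $\gen{D_1}$ and $\gen{D_\gamma}$ are not conjugate in $\B_{12}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\end{document}
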